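\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RM}{\operatorname{RM}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\M}[1]{\left\lVert #1\right\rVert_\infty}
\newcommand{\one}{\mathbf{1}}

\title{The Covering Radii of $\RM(1,11)$ and $\RM(1,13)$\\ are $1000$ and $4048$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5em}

Write $\rho(1,n)$ for the covering radius of the first order Reed--Muller
code of length $2^n$, that is, the largest nonlinearity of a Boolean
function on $n$ variables. For odd $n$ its value was known only up to
$n=9$. The equality $\rho(1,9)=242$ was obtained this year, with computer
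assistance, by Hou, Sabo and Slaughter \cite{HSS}, by Wang, Lou and Wang
\cite{WLW}, and by Li \cite{Li}. In the next three odd dimensions the best
bounds were
\[
 996\le\rho(1,11)\le1000,\quad
 4040\le\rho(1,13)\le4050,\quad
 16276\le\rho(1,15)\le16292.
\]
The upper bounds are due to Hou \cite{Hou}. The first two lower bounds are
due to Kavut and Y\"ucel \cite{KY}, and the third to Patterson and
Wiedemann \cite{PW}.

We prove that
\[
 \rho(1,11)=1000\qquad\text{and}\qquad\rho(1,13)=4048.
\]
The main step is an explicit function on eleven variables whose Walsh
coefficients all have magnitude $16$ or $48$. It gives
$\rho(1,n)\ge2^{n-1}-3\cdot2^{(n-5)/2}$ for every odd $n\ge11$, and in
particular raises the 1983 bound of Patterson and Wiedemann to
$\rho(1,15)\ge16288$. At $n=9$ the same expression equals $244$, the value
excluded in \cite{HSS,Li,WLW}, so eleven is the exact threshold. Our
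arguments use no computer and no classification.

\section{Preliminaries}

We keep the notation of \cite{HSS}. For $g:\F^n\to\mathbb Z$, let
$(H_ng)(a)=\sum_xg(x)(-1)^{a\cdot x}$. Orthogonality of characters gives
$H_n^2=2^nI$ and, for $T=H_ng$ and $u\in\F^n$,
\begin{equation}\label{eq:correlation}
 \sum_aT(a)T(a+u)=2^n\sum_xg(x)^2(-1)^{u\cdot x}.
\end{equation}
The case $u=0$ is Parseval's identity. A Boolean function $f:\F^n\to\F$
has sign function $s_f=(-1)^f$, Walsh transform $W_f=H_ns_f$, and
nonlinearity
\begin{equation}\label{eq:NL}
 \NL(f)=2^{n-1}-\tfrac12\M{W_f}.
\end{equation}
Finding $\rho(1,n)=\max_f\NL(f)$ therefore amounts to minimizing the even
integer $\M{W_f}$. By ``quadratic'' we mean of degree at most two.

For $\alpha,\beta\in\F$, summing first over $t_1$ shows that
\begin{equation}\label{eq:pair}
 \sum_{t_1,t_2\in\F}(-1)^{t_1t_2+\alpha t_1+\beta t_2}=2(-1)^{\alpha\beta}.
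\end{equation}
In particular, adding to $f$ the product of two new variables doubles
$\M{W_f}$.

The first lemma is \cite[Lemma~1]{HSS}. It is needed only for the upper
bounds.

\begin{lemma}\label{lem:digit}
Let $1\le k<n$, and let $f:\F^n\to\F$ have all its Walsh coefficients
congruent to $c$ modulo $2^k$. Then the parity of $(W_f-c)/2^k$ is a
Boolean function of degree less than $k$.
\end{lemma}
\begin{proof}
Expand $W_f(a)=\sum_xs_f(x)\prod_i(1-2a_ix_i)$ as a multilinear polynomial
over $\mathbb Z$. A monomial of degree $j$ has as its coefficient $(-2)^j$
times a sum of $2^{n-j}$ signs, which is a multiple of $2^{k+1}$ when
$j\ge k$. The polynomial $(W_f-c)/2^k$ is integer-valued on $\{0,1\}^n$,
so its coefficients are integers, and those of degree at least $k$ are
even.
\end{proof}

The construction rests on three identities. For $u\in\F^3$, define
\begin{align*}
 \pi(u)&=u_1u_2u_3, & P(u)&=(u_2u_3,\;u_1u_3,\;u_1u_2),\\
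 A(u)&=(u_1,u_2,0), & B(u)&=(0,u_2,u_3).
\end{align*}
Put $\one=(1,1,1)$. Let $\delta(u)$ be the integer $1$ if $u=\one$, and
the integer $0$ otherwise.

\begin{lemma}\label{lem:identities}
For all $u,w\in\F^3$,
\begin{align}
 \pi(u+w)&=\pi(u)+w\cdot P(u)+u\cdot P(w)+\pi(w),\label{eq:one}\\
 u\cdot P(u+w)&=\pi(u)+u\cdot P(w),\label{eq:two}\\
 \bigl(w\cdot A(u)\bigr)\bigl(w\cdot B(u)\bigr)
   &=P(w)\cdot P(u)+w_2u_2.\label{eq:three}
\end{align}
In particular, $u\cdot P(u)=\pi(u)$.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:one} is the expansion of $\prod_i(u_i+w_i)$. The left
side of \eqref{eq:two} is
\[
 u_1(u_2+w_2)(u_3+w_3)+u_2(u_1+w_1)(u_3+w_3)+u_3(u_1+w_1)(u_2+w_2).
\]
Here $u_1u_2u_3$ occurs three times, each monomial $u_iu_jw_k$ twice, and
each monomial $u_iw_jw_k$ once, where $\{i,j,k\}=\{1,2,3\}$. Finally,
\eqref{eq:three} is the expansion of $(w_1u_1+w_2u_2)(w_2u_2+w_3u_3)$,
using $(w_2u_2)^2=w_2u_2$.
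\end{proof}

\section{A Spectrum on Six Variables}

For $w,x,y\in\F^3$, define
\[
 m(w)=\one\cdot w+\pi(w),\qquad h(x,y)=x\cdot y+m\bigl(x+P(y)\bigr).
\]
Thus $h$ is a quadratic bent function altered at the eight points where
$x+P(y)=\one$. Up to affine equivalence, these points form the exceptional
configuration in a theorem of Xie, Xu and Xu \cite{XXX}. The summation
over $x$ below is the usual one for Maiorana--McFarland functions
\cite{McF}.

\begin{proposition}\label{prop:six}
Let $a,b\in\F^3$ and $w=b+P(a)$. Then
\[
 W_h(a,b)=\bigl(24\,\delta(w)-4\bigr)(-1)^{a\cdot b+m(w)}.
\]
\end{proposition}
\begin{proof}
Insert the inversion formula $s_m(v)=\frac18\sum_uW_m(u)(-1)^{u\cdot v}$,
with $v=x+P(y)$, into the definition of $W_h$. This gives
\[
 W_h(a,b)=\frac18\sum_uW_m(u)\sum_y(-1)^{u\cdot P(y)+b\cdot y}
          \sum_x(-1)^{x\cdot(y+u+a)}.
\]
The innermost sum is eight when $y=u+a$ and zero otherwise. By
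\eqref{eq:two},
\[
 u\cdot P(u+a)+b\cdot(u+a)=a\cdot b+\pi(u)+u\cdot w.
\]
Hence
\[
 (-1)^{a\cdot b}W_h(a,b)=\sum_uW_m(u)(-1)^{\pi(u)+u\cdot w}
   =8s_m(w)-2W_m(\one)(-1)^{\one\cdot w},
\]
because $\pi(u)$ changes the sign of the term $u=\one$ and of no other.
The definition of $m$ gives $W_m(\one)=\sum_v(-1)^{\pi(v)}=6$ and
$(-1)^{\one\cdot w}=(1-2\delta(w))s_m(w)$. The right side is therefore
$(8-12+24\delta(w))s_m(w)$.
\end{proof}

\section{Concatenation of Eight Copies}

For $x,y,z\in\F^3$ and $t_1,t_2\in\F$, define
\begin{equation}\label{eq:F}
 F(x,y,z,t_1,t_2)
  =h\bigl(x+t_1A(z)+t_2B(z),\;y+P(z)\bigr)+y\cdot z+t_1t_2.
\end{equation}
For each of the eight values of $z$, this is a copy of $h+t_1t_2$, up to
an affine change of variables and a linear term. The term $y\cdot z$
ensures that at every frequency exactly one copy has a large Walsh
coefficient. The changes of variables align the signs of the eight
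coefficients.

\begin{proposition}\label{prop:eleven}
The function $F$ has $1792$ Walsh coefficients of magnitude $48$ and $256$
of magnitude $16$.
\end{proposition}
\begin{proof}
Fix a frequency $(a,b,c,d_1,d_2)$, paired with $(x,y,z,t_1,t_2)$ in that
order, and put $w=b+P(a)$. In the sum defining $W_F$, replace $x$ and $y$
by the summation variables
\[
 X=x+t_1A(z)+t_2B(z),\qquad Y=y+P(z).
\]
The exponent $F+a\cdot x+b\cdot y+c\cdot z+d_1t_1+d_2t_2$ becomes
\begin{align*}
 &h(X,Y)+a\cdot X+(b+z)\cdot Y\\
 &\quad+t_1t_2+\bigl(d_1+a\cdot A(z)\bigr)t_1+\bigl(d_2+a\cdot B(z)\bigr)t_2\\
 &\quad+(b+z)\cdot P(z)+c\cdot z.
\end{align*}
The sum over $X,Y$ is $W_h(a,b+z)$, given by Proposition~\ref{prop:six}.
The sum over $t_1,t_2$ is given by \eqref{eq:pair}. We obtain
\begin{equation}\label{eq:WF}
 \begin{aligned}
 W_F(a,b,c,d_1,d_2)
  &=\sum_z\bigl(48\,\delta(w+z)-8\bigr)(-1)^{\lambda(z)}\\
  &=48(-1)^{\lambda(w+\one)}-8\sum_z(-1)^{\lambda(z)},
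 \end{aligned}
\end{equation}
where
\begin{align*}
 \lambda(z)={}&c\cdot z+a\cdot(b+z)+m(w+z)+(b+z)\cdot P(z)\\
   &+\bigl(d_1+a\cdot A(z)\bigr)\bigl(d_2+a\cdot B(z)\bigr).
\end{align*}

We claim that $\lambda$ is affine. Write $\equiv$ for equality up to an
affine function of $z$. Since $A$ and $B$ are linear,
Lemma~\ref{lem:identities} gives
\begin{align*}
 m(w+z)&\equiv\pi(z)+w\cdot P(z),\\
 (b+z)\cdot P(z)&=\pi(z)+b\cdot P(z),\\
 \bigl(d_1+a\cdot A(z)\bigr)\bigl(d_2+a\cdot B(z)\bigr)
   &\equiv P(a)\cdot P(z).
\end{align*}
Adding these yields $\lambda(z)\equiv(w+b+P(a))\cdot P(z)=0$, as claimed.

If $\lambda$ is not constant, it is balanced, and \eqref{eq:WF} equals
$\pm48$. If $\lambda$ is constant, then \eqref{eq:WF} equals
$\pm(48-64)$. For given $a,b,d_1,d_2$, exactly one $c$ makes $\lambda$
constant, so the second case occurs $2^8$ times.
\end{proof}

\section{Two Upper Bounds}

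The next lemma adapts the reductions used for nine variables in
\cite[\S3]{HSS}; see also \cite{Li,WLW}.

\begin{lemma}\label{lem:normal}
Let $n\ge4$, and let $M\equiv4\pmod8$ be a positive integer with
$M^2+(M-4)^2<2^{n+1}$. Suppose that some $f:\F^n\to\F$ has $\M{W_f}<M+4$.
Then there are $T:\F^n\to\mathbb Z$, a quadratic Boolean function $q$, and
$\kappa\in\{0,8\}$ such that
\begin{equation}\label{eq:Tvalues}
 |T(a)|\le M,\qquad T(a)\equiv4+8q(a)\pmod{16}
\end{equation}
for all $a$, and
\begin{equation}\label{eq:Tmoments}
 2^{-n}\sum_aT(a)^2=2^n+\kappa,\qquad
 2^{-n}\sum_aT(a)T(a+u)=\kappa\quad(u\ne0).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:digit} with $k=1$, the Walsh coefficients of $f$ are
either all $0$ or all $2$ modulo four.

In the first case $\M{W_f}\le M$, and the parity of $W_f/4$ is affine.
Unless it is identically one, at least half of the coefficients are
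multiples of eight, and so have magnitude at most $M-4$. Parseval would
then give $2^{n+1}\le M^2+(M-4)^2$. Hence $W_f\equiv4\pmod8$, and we take
$g=s_f$ and $T=W_f$.

In the second case the parity of $(W_f(a)-2)/4$ is an affine function
$a\cdot v+\varepsilon$. Replacing $f(x)$ by $f(x+v)+\varepsilon+1$ negates
exactly those coefficients that are $2$ modulo eight. We may therefore
assume $W_f\equiv6\pmod8$. Let $g$ be obtained from $s_f$ by subtracting
two at the origin, and take $T=W_f-2$. Then $T\equiv4\pmod8$ and
$-M-4\le T\le M$, so that $|T|\le M$.

In both cases $T=H_ng$, and the parity $q$ of $(T-4)/8$ is quadratic by
Lemma~\ref{lem:digit} with $k=3$. This proves \eqref{eq:Tvalues}. Moreover
$g(x)^2=1$ for $x\ne0$, while $g(0)^2=1+\kappa$ with $\kappa\in\{0,8\}$.
Now \eqref{eq:Tmoments} follows from \eqref{eq:correlation}.
\end{proof}

The first bound consists of two instances of the bound in \cite{Hou}.

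\begin{proposition}\label{prop:48}
Every function on eleven variables has $\M{W_f}\ge48$, and every function
on fifteen variables has $\M{W_f}\ge184$.
\end{proposition}
\begin{proof}
Take $(n,M)=(11,44)$ or $(15,180)$. In both cases $M^2<2^n$, so
Lemma~\ref{lem:normal} would apply to a counterexample. But then
\eqref{eq:Tvalues} and \eqref{eq:Tmoments} give $2^n\le M^2$.
\end{proof}

For thirteen variables we also use the fact that a quadratic form in odd
dimension has a degenerate bilinear form. The same fact underlies the
seven-variable argument in \cite[\S4]{HSS}.

\begin{proposition}\label{prop:96}
Every function on thirteen variables has $\M{W_f}\ge96$.
\end{proposition}
\begin{proof}
Suppose not. Since $92^2+88^2=16208<2^{14}$, Lemma~\ref{lem:normal}
applies with $M=92$. Every value of $T$ has magnitude $92$ or at most
$84$. Let $\eta$ be the proportion of positions of the second kind. By
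\eqref{eq:Tmoments},
\[
 8192\le92^2-(92^2-84^2)\eta=8464-1408\eta,
\]
so $\eta\le272/1408<1/5$.

The alternating form $q(a+u)+q(a)+q(u)+q(0)$ has even rank, so its radical
in $\F^{13}$ contains some $u\ne0$. For this $u$, the sum $q(a+u)+q(a)$ is
a constant $\varepsilon$. Negation exchanges the residues $4$ and $12$
modulo $16$. Hence, by \eqref{eq:Tvalues}, the function
$T'(a)=(-1)^\varepsilon T(a+u)$ satisfies
\[
 T'(a)\equiv T(a)\pmod{16}\quad\text{for all }a.
\]
On a proportion at least $1-2\eta$ of the positions, both $T$ and $T'$
have magnitude $92$. There they are equal, because
$92\not\equiv-92\pmod{16}$. Elsewhere their product is at least $-92^2$.
Thus
\[
 (-1)^\varepsilon\kappa=2^{-13}\sum_aT(a)T'(a)\ge92^2(1-4\eta)>\frac{92^2}5,
\]
which is impossible for $\kappa\in\{0,8\}$.
\end{proof}

\section{The Witness and the Covering Radii}

For readers who wish to generate the truth table, here is \eqref{eq:F} in
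coordinates. Over $\F$, set
\[
\begin{array}{lll}
 X_1=x_1+t_1z_1,       & Y_1=y_1+z_2z_3,\quad & U_1=X_1+Y_2Y_3,\\
 X_2=x_2+(t_1+t_2)z_2,\quad & Y_2=y_2+z_1z_3, & U_2=X_2+Y_1Y_3,\\
 X_3=x_3+t_2z_3,       & Y_3=y_3+z_1z_2,      & U_3=X_3+Y_1Y_2.
\end{array}
\]
Then
\[
 F=\sum_{i=1}^3\bigl(X_iY_i+y_iz_i+U_i\bigr)+U_1U_2U_3+t_1t_2.
\]
At the zero frequency $\lambda(z)=z_1+z_2+z_3$, so \eqref{eq:WF} gives
$W_F(0)=-48$, and the table has weight $1048$. The multiplicities in
Proposition~\ref{prop:eleven} agree with Parseval, as
$1792\cdot48^2+256\cdot16^2=2^{22}$.

\begin{theorem}\label{thm:main}
We have $\rho(1,11)=1000$ and $\rho(1,13)=4048$. For odd $n$, the
inequality
\begin{equation}\label{eq:general}
 \rho(1,n)\ge2^{n-1}-3\cdot2^{(n-5)/2}
\end{equation}
holds if and only if $n\ge11$.
\end{theorem}
\begin{proof}
Let $n\ge11$ be odd, and add to $F$ the products of $(n-11)/2$ disjoint
pairs of new variables. By Proposition~\ref{prop:eleven} and
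\eqref{eq:pair}, the resulting function has Walsh maximum
$48\cdot2^{(n-11)/2}=3\cdot2^{(n-3)/2}$. By \eqref{eq:NL}, this proves
\eqref{eq:general}. Its right side is $1000$ at $n=11$ and $4048$ at
$n=13$. Propositions~\ref{prop:48} and~\ref{prop:96} supply the matching
upper bounds.

If \eqref{eq:general} held for an odd $n\le9$, adding products in the same
way would give $\rho(1,9)\ge244$. This contradicts $\rho(1,9)=242$
\cite{HSS,Li,WLW}, a result used only for this converse.
\end{proof}

The smallest open case is now $n=15$, which we do not settle. There
Theorem~\ref{thm:main} and Proposition~\ref{prop:48} leave
\[
 16288\le\rho(1,15)\le16292.
\]
Equality in \eqref{eq:general} cannot persist for all odd $n$. The bound
says that $2^{-n/2}\min_f\M{W_f}\le3/\sqrt8$, whereas Schmidt \cite{Sch}
proved that this ratio tends to $1$.

\end{document}
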